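\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}\newcommand{\cU}{\mathcal U}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{\large\bf Density of hyperbolicity and mode-locking for real-analytic quasiperiodically forced circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every irrational frequency and every width of the strip of analyticity, an open and dense set of real-analytic quasiperiodically forced circle diffeomorphisms is uniformly hyperbolic, and in particular mode-locked. It is enough to perturb the forcing: unless all fibre maps are rotations, the system becomes hyperbolic after adding an arbitrarily small trigonometric polynomial in the base variable. Hence hyperbolic parameters are dense in generic analytic twist families, and their rotation number is a devil's staircase.
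\end{abstract}

\section{Introduction}

A circle diffeomorphism with a hyperbolic periodic orbit keeps its rotation number under small perturbations. This effect is known as \emph{mode-locking}. Morse--Smale diffeomorphisms of the circle are open and dense in every regularity class, the analytic one included, so mode-locking is the topologically typical behaviour.

We prove the corresponding statement for \emph{quasiperiodically forced (qpf) circle diffeomorphisms}. With $\T=\R/\Z$, these are the diffeomorphisms
\[
f:\T^2\to\T^2,\qquad f(\theta,x)=(\theta+\omega,f_\theta(x)),
\]
which are homotopic to the identity and have irrational frequency $\omega$. We identify $f$ with a lift $F_\theta(x)=F(\theta,x)$ of its fibre maps, and write $F^n_\theta$ for the fibre maps of the iterates. The rotation number $\rho(F)=\lim (F^n_\theta(x)-x)/n$ is a uniform limit, independent of $(\theta,x)$, and is continuous and monotone in $F$ \cite{H}. The map is \emph{mode-locked} if $\rho(F-\eps)=\rho(F+\eps)$ for some $\eps>0$. This is equivalent to the existence of an annulus that some iterate sends into its own interior \cite{BJ}.

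The best understood examples are projective actions of $\mathrm{SL}(2,\R)$-cocycles. For these, mode-locking means uniform hyperbolicity, and in the Schr\"odinger case its density in the energy means Cantor spectrum. The continuous category was treated in \cite{ABD}, and analytic potentials with positive Lyapunov exponent in \cite{GS,GJY,HSY}. Very recently, Li, You and Zhou \cite{LYZ} and Wang and Xu \cite{WX} obtained Cantor spectrum for generic analytic potentials at every irrational frequency. The second paper also proves that uniform hyperbolicity is dense among smooth and analytic $\mathrm{SL}(2,\R)$-cocycles homotopic to the identity.

For nonlinear fibre maps there are perturbative results \cite{WJ,KWYZ}, but the global results in the literature allow perturbations that are only $C^0$-small in $\theta$. Wang, Zhou and J\"ager \cite{WZJ} showed that mode-locking is $C^0$-open and dense for a residual set of frequencies. Zhang \cite{Z} extended this to all irrational frequencies and to more general bases. Wang and Zhang \cite{WZ} treated smooth fibre maps that depend continuously on $\theta$, as well as continuous additive forcing of analytic circle maps, and asked whether mode-locking is $C^1$-generic. We work in the analytic topology and obtain a stronger property.

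\begin{definition}\label{d.hyp}
A qpf circle diffeomorphism is \emph{hyperbolic} if there is $n\geq1$ such that
\[
\min\{\partial_xF^n_\theta(x),\,\partial_xF^{-n}_\theta(x)\}<1\qquad\text{for all }(\theta,x).
\]
\end{definition}

This condition is $C^1$-open and implies mode-locking. It is the forced analogue of the Morse--Smale property: there are finitely many attracting and repelling closed curves, and all other orbits run from the latter to the former (see Lemma~\ref{l.hyp} and the comment after it).

For $h>0$, let $\cE_h$ be the Banach space of functions $u:\T\to\R$ with $\|u\|_h=\sum_k|\hat u(k)|e^{2\pi h|k|}<\infty$. We call its elements \emph{forcings}, and denote by $F+u$ the system with fibre maps $F_\theta+u(\theta)$.

\begin{thm}\label{t.main}
Let $\omega$ be irrational, and let $F$ be a real-analytic qpf circle diffeomorphism with frequency $\omega$ and $\partial_xF\not\equiv1$. For all $h,\eps>0$ there is a real trigonometric polynomial $u$ with $\|u\|_h<\eps$ such that $F+u$ is hyperbolic, and hence mode-locked.
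\end{thm}

The hypothesis on $F$ is necessary, since $\partial_xF\equiv1$ gives $\rho(F+u)=\rho(F)+\int u$.

Let $\mathcal F^h_\omega$ be the space of qpf circle diffeomorphisms with frequency $\omega$ for which $F(\theta,x)-x$ has a bounded holomorphic extension to $\{|\Im\theta|,|\Im x|<h\}$. We use the supremum distance on this domain.

\begin{cor}\label{c.main}
For every irrational $\omega$ and every $h>0$, the hyperbolic maps are open and dense in $\mathcal F^h_\omega$. They are also open and dense among the $C^r$ qpf circle diffeomorphisms with frequency $\omega$, for $1\leq r\leq\infty$. The same holds for the mode-locked maps.
\end{cor}

Since analytic maps are $C^0$-dense, this contains the main theorem of \cite{WZJ}. It also answers the question from \cite{WZ}.

For parameter families, let $\mathcal P^h_\omega$ consist of the families $(F_\tau)_{\tau\in\R}$ in $\mathcal F^h_\omega$ that satisfy the twist condition $\partial_\tau F_\tau>0$ and for which $F_\tau(\theta,x)-x-\tau$ is periodic in all three variables, with a bounded holomorphic extension to the strip of width $h$. We again use the supremum distance.

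\begin{thm}\label{t.families}
Let $\omega$ be irrational and $h>0$.
\begin{itemize}
\item[(a)] For a residual set of families in $\mathcal P^h_\omega$, the hyperbolic parameters are open and dense. In particular, $\tau\mapsto\rho(F_\tau)$ is a devil's staircase.
\item[(b)] Let $(F_t)$ be a $C^1$-continuous family of maps as in Theorem~\ref{t.main}, indexed by a separable metric space. For a residual set of $u\in\cE_h$, the set of $t$ for which $F_t+u$ is hyperbolic is open and dense.
\end{itemize}
\end{thm}

These results concern Baire category. We make no claim about the measure of the hyperbolic parameters or about a prescribed forcing. The proof uses that the base is one-dimensional; with several frequencies, analytic Schr\"odinger operators can have a single interval as their spectrum \cite{GSV}.

\section{Notation and preliminaries}

The letters $c,C$ denote positive constants that may change between occurrences. We write $\|\cdot\|_0$ for the supremum norm on $\T$, $\|t\|$ for the distance from $t$ to $\Z$, and $\theta_k=\theta+k\omega$.

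\begin{lem}\label{l.hyp}
Hyperbolic maps are mode-locked.
\end{lem}
\begin{proof}
For some $\delta>0$ the closed sets $U^\pm=\{\partial_xF^{\pm n}\leq e^{-\delta}\}$ cover $\T^2$. Neither contains a whole fibre, so both meet every fibre. The chain rule gives $f^n(U^+)\subseteq\T^2\setminus U^-\subseteq\operatorname{int}U^+$. Hence $U^+$ is still forward invariant under the $n$-th iterate of $F+\tau$ when $|\tau|\leq\eps$ and $\eps$ is small. For $(\theta,x)\in U^+$ and all $k\geq0$, the interval $\{(F+\tau)^{kn}_\theta(x):|\tau|\leq\eps\}$ therefore has length less than one.
\end{proof}

Every orbit outside the compact sets $\bigcap_{k\geq0}f^{\pm kn}(U^\pm)$ runs from one of them to the other. The fibres are uniformly contracted or expanded along these sets, so they are finite unions of closed curves \cite{SS}. We will not use this description.

\paragraph{Weights.} Let $(x_k)_{0\leq k\leq n}$ be an orbit of $G=F+u$ over the phase $\theta$. Put
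\[
w_k=1/\partial_xG^k_\theta(x_0),\qquad W=\sum_{k=1}^nw_k,\qquad S=\sum_{k=1}^nw_k\,\partial_\theta G(\theta_{k-1},x_{k-1}).
\]
We also use $W$ and $S$ for the sums over a part of the orbit. The derivatives of $x_n$ with respect to the phase, and in the direction of a forcing $v$, are
\begin{equation}\label{e.der}
\partial_\theta x_n=S/w_n,\qquad \partial_vx_n=\sum_{k=1}^nw_k\,v(\theta_{k-1})/w_n .
\end{equation}
For a constant forcing $\tau$ we have $\partial_\tau x_n=W/w_n\geq1$, and
\begin{equation}\label{e.twist}
(G+\tau+1)^n_\theta(x)=(G+\tau)^n_\theta(x)+n .
\end{equation}

\paragraph{Blocks.} A \emph{frame with $N$ sheets} is a pair $(X,Y)$ of unions of $N$ open arcs, such that the $2N$ arcs alternate and have disjoint closures. A \emph{block} of length $n$ is a map $G^n_\theta$ together with frames $(X,Y)$ at its beginning and $(X',Y')$ at its end. An orbit \emph{crosses} the block if it starts outside $Y$ and ends outside $X'$. The block is \emph{trapping} if no orbit crosses it. It is \emph{$\lambda$-hyperbolic} if, in addition, its derivative outside $Y$ and the derivative of its inverse outside $X'$ are at most $e^{-\lambda n}$. Concatenated blocks always share their frame at the junction, and we usually omit the primes.

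\begin{lem}\label{l.blocks}
\begin{itemize}
\item[(a)] Concatenations of trapping, or $\lambda$-hyperbolic, blocks have the same property. A concatenation of trapping blocks is $\lambda/2$-hyperbolic if $\lambda$-hyperbolic blocks make up all but a sufficiently small fraction of its length.
\item[(b)] A crossing orbit remains crossing when trapping blocks are deleted at either end.
\item[(c)] Along a concatenation of $\lambda$-hyperbolic blocks of length at most $\ell$, an orbit starting outside $Y$ satisfies $w_j/w_k\leq e^{C\ell-\lambda(k-j)}$ for $j\leq k$. An orbit ending outside $X$ satisfies the same bound for $w_k/w_j$.
\item[(d)] If one forward orbit in the base can be cut into $\lambda$-hyperbolic blocks of bounded length, then $G$ is hyperbolic.
\end{itemize}
\end{lem}
\begin{proof}
Along trapping blocks, an orbit starting outside $Y$ lies in $X$ at all later junctions. An orbit ending outside $X$ lies in $Y$ at all earlier ones. Together with $|\log\partial_xG|\leq C$ this gives (a)--(c). At a junction, every point is outside $X$ or outside $Y$. So in case (d), for a fixed large $n$, the minimum in Definition~\ref{d.hyp} is at most $1/2$ on a dense set of fibres, and hence everywhere.
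\end{proof}

\paragraph{Returns.} Let $p<Q$ be consecutive denominators of the convergents of $\omega$. Then $1/(2Q)<\|p\omega\|<1/Q$, and $\|t\omega\|\geq\|p\omega\|$ for $0<t<Q$. Any $Q$ consecutive points of an orbit meet every closed interval of length $2/Q$. Modulo $1/p$, the phase moves by $\pm\|p\omega\|/p$ at each step.

A \emph{$Q$-interval} is a half-open interval of length $\|p\omega\|$. It splits into two subintervals with first return times $Q$ and $Q+p$. Their three endpoints are called \emph{special points}.

\paragraph{Random forcings.} Put $H=2\pi h+1$. Let $\mu$ be the law of the Fourier series whose real coefficients of order $k$ are independent centred Gaussians with standard deviation $e^{-Hk}$. It has full support in $\cE_h$, and translations by trigonometric polynomials preserve its null sets. For every Borel set $Z$, we have $\mu(Z\triangle(Z-v))\to0$ as the Cameron--Martin norm of $v$ tends to zero \cite[Chapter 2]{Bo}. If $v$ has degree $d$, this norm is at most $Ce^{Hd}\|v\|_0$.

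\section{Strategy of the proof}

We fix $F$, $h$ and an open ball $\cU\subseteq\cE_h$ around $0$. Hyperbolicity is open and trigonometric polynomials are dense in $\cE_h$, so it suffices to find one $u\in\cU$ for which $F+u$ is hyperbolic.

\begin{enumerate}
\item[\bf Step 1] A set of forcings in $\cU$ that is not $\mu$-null produces finitely many measurable attractors and repellers, all with non-zero exponents. We deduce this from the boundary behaviour of a complex rotation number.
\item[\bf Step 2] For a typical such forcing and a suitable large denominator $q$, the first return to a $q$-interval is hyperbolic outside exponentially small zones around boundedly many critical phases.
\item[\bf Step 3] A polynomial of degree $\delta q$ can be prescribed along the relevant orbit segments, at a cost of $e^{C\delta q}$ in the analytic norm. We use this twice. First, if there are critical phases at all, then each fibre has only one attracting point. Secondly, the critical phases can be moved independently by $e^{-o(q)}$.
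\item[\bf Step 4] The critical phases carry signs with sum zero. We match opposite signs and move each pair onto one orbit, so that all pairs cancel simultaneously. For Liouvillean frequencies this may require passing to a second return map first.
\end{enumerate}

Several ideas here have predecessors. Complex rotation numbers go back to Arnold, and their boundary values for a single circle map are studied in \cite{BG}. The analytic continuation in Step 1 is modelled on Avila's proof that positive exponents are dense \cite{A}. Critical phases come from Young's work \cite{Y}, and resonances between them are used to open gaps or plateaus in \cite{GS,WJ}. Exponentially small perturbations of degree $o(q)$ appear in \cite{LYZ}.

The closest scheme is that of Wang and Xu \cite{WX} for linear cocycles. It also bounds the number of critical points by averaging over a parameter, balances their signs and handles repeated passages. It then removes them successively, by counting real roots of a determinant. Nonlinear maps have no such determinant and may have several attractors. Step 3 and the simultaneous cancellation deal with these two difficulties.

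\section{Proof of Theorem~\ref{t.main}}

The common periods of the functions $\partial_xF_\theta$ form a group $d^{-1}\Z$, and $F_\theta(x+1/d)=F_\theta(x)+1/d$. Replacing $F$ by $dF(\theta,x/d)$, we may assume $d=1$. By analyticity in $\theta$,
\begin{equation}\label{e.nosym}
\partial_xF_\theta\text{ has only integer periods, for all but countably many }\theta.
\end{equation}

\subsection*{Step 1: measurable hyperbolicity}

We call $G=F+u$ \emph{measurably hyperbolic with $N$ sheets} if there are $\lambda>0$ and measurable invariant families $A(\theta),R(\theta)\subseteq\T$ of alternating $N$-point sets such that the following holds for almost every $\theta$. The points of $A(\theta)$ have forward Lyapunov exponent less than $-3\lambda$. Each component of $\T\setminus R(\theta)$ is forward asymptotic to the point of $A(\theta)$ that it contains. The same holds in backward time with $A$ and $R$ exchanged.

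\begin{prop}\label{p.1}
The set of $u\in\cU$ for which $F+u$ is measurably hyperbolic is not $\mu$-null.
\end{prop}

The proof needs three lemmas.

\begin{lem}\label{l.alt}
If $G$ is not measurably hyperbolic, then one of the following holds.
\begin{itemize}
\item[(i)] For every $k$, the $k$-fold fibre product of $G$ has an invariant probability measure carried by tuples of distinct points.
\item[(ii)] Some ergodic measure of $G$ has fibre exponent zero.
\end{itemize}
\end{lem}
\begin{proof}
Suppose that (ii) fails and that (i) fails for some $k$. Taking relatively independent products, we see that the fibre measures of any invariant measure are supported on fewer than $k$ points. Distinct ergodic measures have disjoint sets of atoms, so there are fewer than $k$ of them. Let $A(\theta)$ and $R(\theta)$ consist of the atoms of those with negative and positive exponent, respectively.

By the local stable manifold theorem and recurrence, the points forward asymptotic to a point of $A(\theta)$ form an open arc. This arc contains no other point of $A(\theta)\cup R(\theta)$, since the smallest gap in that set is bounded below at infinitely many times. The endpoints of these arcs form a measurable invariant family of finite sets. They therefore carry an invariant measure, and lie in $A\cup R$ almost surely. Since the arcs are open and disjoint, the endpoints lie in $R$. The same argument in backward time shows that $G$ is measurably hyperbolic.
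\end{proof}

The next lemma is a variant of the $C^0$ results in \cite{Z,WZ}.

\begin{lem}\label{l.C0}
There are trigonometric polynomials $b$, with $\|b\|_0$ arbitrarily small, such that $F+b$ is mode-locked.
\end{lem}
\begin{proof}
Mode-locking is $C^0$-open, so a continuous $b$ is enough. Given $\delta>0$, we may assume $\rho(F-\delta)<\rho(F+\delta)$. A coordinate change $x\mapsto x+k\theta$ and a change of lift shift $\rho$ by any prescribed element of $\Z\omega+\Z$. So we may even assume $\rho(F-\delta)<0<\rho(F+\delta)$. Take a closed interval $J$ so short that $(F-\delta)^n_\theta(0)<0<(F+\delta)^n_\theta(0)$ whenever $\theta,\theta_n\in J$ and $n\geq1$.

Finitely many first return segments begin at, or return to, a point of $\partial J$. On each of them choose the constant forcing in $[-\delta,\delta]$ that brings $0$ back to $0$. Extend these values to a continuous function $b_0$ with $\|b_0\|_0\leq\delta$. On every first return segment there is a unique constant $b_1\in[-2\delta,2\delta]$ such that $F+b_0+b_1$ brings $0$ back to $0$. The resulting function $b_1$ is continuous off the exceptional segments. It also tends to $0$ at them, because a limit of return segments that meets one of them is a concatenation of exceptional segments. Thus $b_1$ is continuous, and the orbit of $J\times\{0\}$ under $F+b_0+b_1$ is the graph of a continuous function $y$.

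The function $t\mapsto\int\log\partial_xF_\theta(y(\theta)+t)\,d\theta$ is analytic, and has negative mean by Jensen's inequality. Pick a small $t$ at which it does not vanish, and set $b(\theta)=y(\theta+\omega)+t-F_\theta(y(\theta)+t)$. Then $\|b\|_0\leq4\delta$, and $y+t$ is an invariant graph of $F+b$ with non-zero exponent. By unique ergodicity, a positive or negative iterate sends a thin annulus around this graph into its interior. Hence $F+b$ is mode-locked.
\end{proof}

Now let $g:\T\to\C$ be continuous with $\Im g>0$. For $0\leq j<n$ consider the annuli $\mathcal A_j=\{z\in\C/\Z:0\leq\Im z\leq\Im g(\theta_j)\}$. Glue them cyclically, identifying the point $x$ on the lower boundary of $\mathcal A_{j-1}$ with the point $F_{\theta_j}(x)+g(\theta_j)$ on the upper boundary of $\mathcal A_j$. This gives a complex torus, marked by the lifts, with periods $1$ and $\Omega_{n,\theta}(g)$. Here $\Im\Omega_{n,\theta}>0$, and the marking is such that $\Omega_{n,\theta}=\sum_jg(\theta_j)$ if all $F_\theta$ are the identity. The gluing maps are holomorphic in $x$ and $g$, so the period is holomorphic in $g$ (compare \cite{BG}). We put $\Omega_n(g)=\frac1n\int\Omega_{n,\theta}(g)\,d\theta$.

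\begin{lem}\label{l.energy}
Let $u$ be real and continuous, $0<\eps\leq1$ and $\|\psi-i\|_0\leq1/2$. The sequence $\Omega_n(u+\eps\psi)$ is bounded, and each of its limit points $\Omega$ satisfies
\begin{equation}\label{e.horo}
|\Omega-\rho(F+u)|^2\leq e(u,\eps)\,\Im\Omega ,
\end{equation}
where $e(u,\eps)\leq C$. If $F+u$ is not measurably hyperbolic, then $e(u,\eps)\to0$ as $\eps\to0$.
\end{lem}
\begin{proof}
Consider a real Lipschitz function on $\C$ that increases by $1$ and $\varrho$ under the periods $1$ and $\Omega_{n,\theta}$. Its Dirichlet energy on the torus is at least that of the linear function with the same increments, and hence at least $|\Omega_{n,\theta}-\varrho|^2/\Im\Omega_{n,\theta}$.

Let $G=F+u$, and parametrise $\mathcal A_j$ by $x+y\eps\psi(\theta_j)$ with $0\leq y\leq1$. Given Lipschitz functions $\chi_j$ with $\chi_j(x+1)=\chi_j(x)+1$, we use the test function $y\,\chi_j(G_{\theta_j}^{-1}x)+(1-y)\chi_{j+1}(x)$. Its energy on $\mathcal A_j$ is at most
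\begin{equation}\label{e.energy}
C\eps\big(\|\chi_j'\|_{L^2}^2+\|\chi_{j+1}'\|_{L^2}^2\big)+C\eps^{-1}\|\chi_j\circ G_{\theta_j}^{-1}-\chi_{j+1}\|_{L^2}^2 .
\end{equation}
Let $(x_j)$ be an orbit of $G$. For $j<n$, let $\chi_j$ be the ramp that rises linearly from $0$ to $1$ on $[x_j,x_j+\eps d_j]$ and is constant on the rest of the period. Close up with $\chi_n=\chi_0-\varrho$, where $\varrho=x_n-x_0$. The last annulus then costs an amount bounded independently of $n$. If we average over an invariant measure, $\varrho$ has mean $n\rho(G)$. By Cauchy--Schwarz, \eqref{e.horo} holds whenever $e$ bounds the asymptotic mean energy per annulus. The choice $d_j=1$ gives $e\leq C$.

In case (i) of Lemma~\ref{l.alt}, use the average of the ramps of $k$ orbits, again with $d_j=1$. Then \eqref{e.energy} is always at most $C$, and it is at most $C/k$ when the $k$ points are $C\eps$-separated. So we can achieve $\limsup_{\eps\to0}e\leq C/k$ for every $k$.

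In case (ii), put $L_j=\log\partial_xG^j_\theta(x_0)$ and fix large integers $D,T$. For $aT\leq j\leq(a+1)T$ let
\[
m_j=\max\Big\{\min_{aT\leq k\leq j}L_k,\ \min_{j\leq k\leq(a+1)T}L_k\Big\},\qquad d_j=De^{L_j-m_j}\in[D,De^{CT}].
\]
If $m_j\neq m_{j+1}$, then the smaller of the two equals the corresponding value of $L$. In that case $|m_j-m_{j+1}|\leq C$ and $d_j,d_{j+1}\leq CD$. Therefore \eqref{e.energy} is at most $C/D+CD|m_j-m_{j+1}|+O_{D,T}(\eps^2)$. On each period of length $T$, the variation of $m$ is at most twice the oscillation of $L$. This oscillation has mean $o(T)$ by the ergodic theorem. Let $\eps\to0$, then $T\to\infty$, and finally $D\to\infty$.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{p.1}]
Suppose that the set is null, and let $\cU$ contain the closed ball of radius $3r\leq1$. Take $b$ from Lemma~\ref{l.C0} with $\|b\|_0\leq r/10$, and put $\phi(\tau)=1-\tau^2/r^2$. By Fubini's theorem there is $u$ with $\|u\|_h<r$ and the following two properties. The map $F+u+b$ is mode-locked. For all large integers $m$ and almost every $t\in[-r,r]$, the map $F+u+t+\phi(t)b/m$ is not measurably hyperbolic.

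By Montel's theorem, a subsequence of $\Omega_n(u+\tau+zb)$ converges to a holomorphic function $\Omega(\tau,z)$ on $\{\Im\tau>\|b\|_0|\Im z|\}$. On the upper semicircle from $-r$ to $r$ we have $|\phi(\tau)|=2\Im\tau/r$. Lemma~\ref{l.energy} thus shows that $\Omega(\tau,s\phi(\tau))$ is defined and bounded there for all complex $s$ with $|s|<2$. Its integral $I(s)$ along the semicircle is holomorphic in $s$.

For $s\in[0,1]$ the lemma applies on the whole half-disc, with real part $u+t+s\phi(t)b$ at $\tau=t+i\eps$. So $\Omega(\tau,s\phi(\tau))$ is bounded on the half-disc, and $I(s)=\int_{-r}^r\Omega^*_s(t)\,dt$, where $\Omega^*_s$ denotes the boundary values. For $s=1/m$ these are real almost everywhere, by the last assertion of the lemma. Hence $I$ is real on $(-2,2)$.

Since $\Im\Omega_1^*\geq0$, it follows that $\Omega^*_1$ is real almost everywhere. By \eqref{e.horo} it equals $\rho(F+u+t+\phi(t)b)$, which is constant near $t=0$. Boundary uniqueness shows that $\Omega(\tau,\phi(\tau))$ is a real constant. As $\Im\Omega\geq0$, the function $\Omega$ is then constant on its whole domain. Now \eqref{e.horo} makes $\rho(F+u+t)$ independent of $t\in\R$, contradicting \eqref{e.twist}.
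\end{proof}

\subsection*{Step 2: critical phases}

If $G$ is measurably hyperbolic, the theorems of Lusin and Egorov provide $\eta>0$ and a compact set $\Gamma\subseteq\T$ of measure at least $0.99$ with these properties:
\begin{itemize}
\item $\Gamma$ avoids the exceptional set in \eqref{e.nosym};
\item $A$ and $R$ are continuous on $\Gamma$, and their points are $10\eta$-separated;
\item $\partial_xG^n_\theta\leq e^{-3\lambda n}$ on $A(\theta)$ for all $\theta\in\Gamma$ and all $n$ beyond a fixed bound;
\item points at distance at least $\eta/4$ from $R(\theta)$ approach the orbit of $A(\theta)$ uniformly for $\theta\in\Gamma$;
\item the last two statements hold backwards with $A$ and $R$ exchanged.
\end{itemize}

Let $L=1+\sup_{u\in\cU}\sup|\partial_\theta(F+u)|$. For a denominator $q$, put $\eps=8L/q$ and
\[
D_n(\theta)=\int_0^1\big((G+\eps)^n_\theta(x)-(G-\eps)^n_\theta(x)\big)\,dx .
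\]
Let $Z(N,n_0)$ be the closed set of forcings $u$ with the following property. For every $n\geq n_0$, the map $F+u$ has $N$ orbits of length $n$ over a common phase which stay at least $n^{-12}$ apart in $\T$ and satisfy $w_j/w_k\leq n^5$ for $j\leq k$.

\begin{lem}\label{l.typical}
There are $u\in\cU$ and a sequence of denominators $q$ such that $G=F+u$ is measurably hyperbolic, say with $N$ sheets, and the following hold.
\begin{itemize}
\item[(T1)] For some $n_0$ and every rational $\delta>0$, the probability that $u+\tau+\xi\in Z(N,n_0)$ tends to one. Here $\tau$ is uniform in $[-\frac1{2q},\frac1{2q}]$, and $\xi$ is independent and uniform among the trigonometric polynomials of degree at most $\delta q$ with $\|\xi\|_0\leq e^{-2H\delta q}$.
\item[(T2)] With $\ell=\lfloor q/M\rfloor$, we have $\displaystyle\liminf_{M\to\infty}\liminf_{q\to\infty}\frac M\ell\sum_{n\leq5\ell}\int D_n\,d\theta<\infty$.
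\end{itemize}
\end{lem}
\begin{proof}
The Cameron--Martin norm of $\tau+\xi$ tends to zero uniformly. Along a suitable subsequence of denominators, the convergence in (T1) therefore holds at almost every point of each of the countably many sets $Z(N,n_0)$.

Replace $u$ by $u+t$ and integrate the expression in (T2) over $t$ in a unit interval. By \eqref{e.twist} the result is bounded, because $D_n$ integrates to $2\eps n$. Fatou's lemma shows that (T2) holds $\mu$-almost everywhere.

By Proposition~\ref{p.1}, it remains to show that almost every $u$ with $N$ sheets lies in some $Z(N,n_0)$. By \eqref{e.twist} and Borel--Cantelli, almost every $u$ satisfies $\iint\sum_{k\leq n}\partial_\tau x_k\,d\theta\,dx_0\leq n^4$ for large $n$. Since $w_j/w_k\leq C\partial_\tau x_k$, the bound $w_j/w_k\leq n^5$ holds outside a set of initial conditions of measure $C/n$. So we find $\theta$ with $\theta,\theta_n\in\Gamma$, and an orbit satisfying this bound within $\eta$ of each point of $A(\theta)$. These $N$ orbits are $\eta$-separated at time $n$. If two of them were ever $n^{-12}$-close, induction and bounded distortion would keep them $2n^{-7}$-close until time $n$.
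\end{proof}

We fix this $u$, write $F$ for $F+u$, and translate $\cU$ and $Z=Z(N,n_0)$ accordingly. From now on all objects depend on $q$, which tends to infinity, and we pass to subsequences freely. Constants do not depend on $q$. \emph{The letter $B$ denotes a quantity of size $e^{o(q)}$, uniform in phases and forcings, that may grow between occurrences.} Let $q^-$ be the denominator preceding $q$.

\begin{prop}\label{p.2}
There are a constant $\gamma_0>0$, phases $\Theta$ and frames $(X,Y)$ as follows. For each $n\in\{q,q+q^-\}$, the time interval $[0,n]$ can be cut into pieces of length $o(q)$, called \emph{quiet blocks} and \emph{transitions}. At each cutting time $t$ we have $\Theta_t\in\Gamma$ and a frame with $N$ sheets, whose arcs and gaps are longer than $\eta$. The frames at $0$ and $n$ equal $(X,Y)$. For the maps $F+v$ over the phases $\Theta+s$, with $|s|\leq2/q$ and $\|v\|_0\leq6L/q$, we have:
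\begin{itemize}
\item[(i)] quiet blocks are $\lambda$-hyperbolic and send different arcs of $X$ into different arcs;
\item[(ii)] there are at most $C$ transitions, at distance at least $4\gamma_0q$ from each other and from $0$ and $n$;
\item[(iii)] the map between two cutting times changes by at most $C$ as $s$ and $v$ vary.
\end{itemize}
\end{prop}
\begin{proof}
Let $M\to\infty$ so that the expression in (T2) stays bounded, with $q$ very large compared to $M$. Consider the slots $\{0\}$, $[2\ell,3\ell)$, $[4\ell,5\ell),\ldots,\{n\}$, where the last full slot ends at a distance between $\ell$ and $3\ell$ from $n$. Choose $\Theta$ at random. By the ergodic theorem, with probability at least $0.9$, at least half of the times $t$ in each slot satisfy $\Theta_t\in\Gamma$, for both values of $n$. On this event, choose one such time in each slot, uniformly and independently. Give the block between consecutive chosen times $t<t'$ the cost
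\[
D_{t'-t}(\Theta_t)+\frac1\ell\sum_{k\leq5\ell}\big(D_k(\Theta_t)+D_k(\Theta_{t'-k})\big).
\]
Its expectation is at most $C/M$, and there are at most $CM$ blocks. Fix a small constant $\eta'>0$ and call a block quiet if its cost is at most $\eta'$. By Markov's inequality, we can make the choices so that the total cost is bounded and all blocks within $cq$ of $0$ or $n$ are quiet. Along a subsequence, the positions of the boundedly many other blocks, divided by $q$, converge. Merge those with the same limit, and everything between them, into one transition. This gives (ii).

The perturbed fibre maps lie between $F_{\Theta_k}-\eps$ and $F_{\Theta_k}+\eps$. Let $x$ have distance at least $\eta/2$ from $R(\Theta_t)$. Monotonicity and averaging over the intervals of length $\eta/4$ next to $x$ show that its perturbed orbit satisfies
\[
F^k_{\Theta_t}(x-\eta/4)-4D_k(\Theta_t)/\eta\ \leq\ x_k\ \leq\ F^k_{\Theta_t}(x+\eta/4)+4D_k(\Theta_t)/\eta .
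\]
On a quiet block, this orbit therefore ends within $\eta/2$ of the corresponding orbit in $A$, and its mean distance from that orbit is at most $4\eta'/\eta+o(1)$. If $\eta'$ is small, its derivative is at most $e^{-\lambda(t'-t)}$. The same holds backwards, since the area between two graphs is unchanged by inversion. We take the $\eta$-neighbourhoods of $A(\Theta_t)$ and $R(\Theta_t)$ as frames. At time $n$ we may use the frame of time $0$ instead, because $\|n\omega\|<1/q$ and $A,R$ are continuous on $\Gamma$. This proves (i).

All perturbations of a run of quiet blocks send a lifted arc of $X$ into the same lifted arc, so they differ by at most $2$. On any other block they differ by at most its cost plus $2$. This proves (iii).
\end{proof}

Let $[t^-,t^+]$ be a transition, and choose cutting times at distance $(\gamma_0+o(1))q$ before and after it. Let $a_1,\ldots,a_N$ be the orbits that start at the midpoints of the arcs of $X$ at the earlier time. Let $r_j$, $j\in\Z$, be the orbits that end at the midpoints of the lifted arcs of $Y$ at the later time. Put
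\[
\Delta_{ij}(s,v)=a_i(t^+)-r_j(t^+).
\]
We restrict $v$ to trigonometric polynomials of degree at most $q$, with the norm $\|\cdot\|_0$. Lemma~\ref{l.blocks}(c), repeated differentiation of \eqref{e.der} and Bernstein's inequality bound the derivatives of $\Delta_{ij}$ of any fixed order by $B$. Likewise, the values of $v$ at times more than $m$ away from $t^-$ affect $\Delta_{ij}$, and its first derivative in $v$, by at most $Be^{-\lambda m}$.

\begin{lem}\label{l.sard}
There is $\tau$ with $|\tau|\leq\frac1{2q}$ such that (T1) holds with this $\tau$ fixed, the functions $\Delta_{ij}(\cdot,\tau)$ have at most $C$ zeros in total, and $|\Delta_{ij}|+|\partial_s\Delta_{ij}|\geq1/B$ at $v=\tau$.
\end{lem}
\begin{proof}
For constant forcings, $\partial_\tau\Delta_{ij}\geq1$ and $|\partial_s\Delta_{ij}|\leq L\partial_\tau\Delta_{ij}$. So the zero set of $\Delta_{ij}$ is a graph $\tau=E(s)$ with $|E'|\leq L$. By Proposition~\ref{p.2}(iii), only boundedly many of these graphs meet $\{|\tau|\leq1/q\}$. They stay in $\{|\tau|\leq5L/q\}$, and hence satisfy $|E''|\leq B_0$ for some $B_0=e^{o(q)}\geq1$. The other functions satisfy $|\Delta_{ij}|\geq\frac1{2q}$ for the values of $\tau$ in question.

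Since $\int\#E^{-1}(\tau)\,d\tau=\int|E'|\,ds\leq C/q$, the expected number of zeros is bounded. Next, cut the range of $s$ into $O(B_0)$ intervals of length at most $1/(qB_0)$. On those containing a point with $|E'|\leq1/q$, we have $|E'|\leq2/q$. The $1/(q^2B_0)$-neighbourhoods of their images have total length $O(q^{-2})$, and the lower bound holds for $\tau$ outside them. Finally, (T1) holds conditionally on $\tau$, for all rational $\delta$, outside a set of $\tau$ of probability $o(1)$. So all three requirements can be met.
\end{proof}

Fix this $\tau$. For $v=\tau+\xi$ with $\|\xi\|_0\leq1/B$, the lower bound persists. The zeros in $|s|\leq\frac3{2q}$ continue as smooth functions of $\xi$, with derivatives of any fixed order bounded by $B$. Choose a $q$-interval $J\subseteq\Theta+[-1/q,1/q]$ whose special points have distance at least $c/q$ from all points $\Theta+s$ with $s$ a zero. Such a point is a \emph{critical phase} if it lies in $J$ and its return time is the $n$ to which the transition belongs. We regard the first return maps over $J$ as blocks with frame $(X,Y)$.

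Let $\gamma>0$ be a sufficiently small constant and $\zeta=e^{-\gamma q}$. The \emph{zone} of a critical phase is its $\zeta$-neighbourhood. We \emph{enlarge} each transition by quiet blocks of total length $m_0=(2\gamma/\lambda+o(1))q$ on either side. Take $x$ outside $Y$ at the beginning of the enlarged transition and $x'$ outside $X$ at its end. Let $\Delta^{x,x'}(s)$ be the difference at time $t^+$ between the forward orbit of $x$ and the backward orbit of $x'$. For suitable $i,j$ and all $s$,
\begin{equation}\label{e.approx}
|\Delta^{x,x'}-\Delta_{ij}|\leq B\zeta^2,\qquad|\partial_s\Delta^{x,x'}-\partial_s\Delta_{ij}|\leq B\zeta .
\end{equation}
The first bound is due to contraction. The second follows by interpolation with the bound on second derivatives.

Thus an enlarged transition is trapping unless $s$ is within $B\zeta^2$ of one of its zeros. By Lemma~\ref{l.blocks}(a), \emph{return blocks outside the zones are $\lambda/2$-hyperbolic}. If there are no critical phases, then $F+\tau$ is hyperbolic by Lemma~\ref{l.blocks}(d), and we are done. We therefore assume that critical phases exist.

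\subsection*{Step 3: one sheet and independent motion}

\begin{lem}\label{l.interp}
Let $\Sigma\subseteq\T$ be a union of boundedly many orbit segments, each of length less than $q$. Let $\theta\in\Sigma$ have distance at least $1/B$ from the other points of $\Sigma$. There is a real trigonometric polynomial $P$ of degree less than $\#\Sigma$, with $\|P\|_0\leq B$, that equals $1$ at $\theta$ and vanishes on the rest of $\Sigma$.
\end{lem}
\begin{proof}
Take $P(t)=\prod_{y\in\Sigma\setminus\{\theta\}}\sin^2\pi(t-y)/\sin^2\pi(\theta-y)$. The function $\psi(t)=\log|2\sin\pi t|$ has mean zero. Put $\psi_r=\max\{\psi,\log r\}$. By unique ergodicity, $\sum_y\psi_r(t-y)=\#\Sigma\int\psi_r+o(q)$ uniformly in $t$. Each segment is $\frac1{2q}$-separated, so $\sum_y(\psi_r-\psi)(\theta-y)\leq Cqr\log(1/r)+o(q)$. Letting $r\to0$ gives $\sup_t\sum_y\psi(t-y)\leq o(q)$ and $\sum_y\psi(\theta-y)\geq-o(q)$.
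\end{proof}

\begin{prop}\label{p.one}
We have $N=1$.
\end{prop}
\begin{proof}
Suppose $N\geq2$. Let $z(\xi)$ be a critical phase, arising from $\Delta_{ij}$, and put $\varrho=\sqrt\zeta$.

\emph{Claim: if $\tau+\xi\in Z$, the same transition has a critical phase $z'(\xi)$, arising from some $\Delta_{i'j'}$ with $i'\neq i$, such that $|z-z'|\leq\varrho$.}

Assume that it does not. Other zeros with the same $i$ are at least $1/B$ away. So the enlarged transition is trapping at distances between $\varrho/4$ and $\varrho/2$ from $z$, on both sides. The two maps it induces on the set of arcs of $X$ differ exactly at the arc belonging to $a_i$. Hence one of them is not injective. Let $I$ be the corresponding interval of length $\varrho/4$. Let $Q$ be the first denominator with $Q\geq10/\varrho$, and put $n=5Q$.

We show that every base orbit of length $n$ contains a non-injective trapping block, flanked on both sides by hyperbolic blocks that contract by a factor smaller than $n^{-12}$. If $Q\leq\varrho^{-3}$, take the first visit to $I$, with the enlarged transition and the quiet blocks around it. This works because $\gamma$ is small compared to $\lambda\gamma_0$. If $Q>\varrho^{-3}$, let $p<10/\varrho$ be the preceding denominator. Some subinterval $I'\subseteq I$ of length $c\varrho$ avoids all zones modulo $1/p$. Within $n$ steps the phase traverses $I'$ modulo $1/p$, which takes at least $c\varrho Qp$ steps. During this time the orbit meets no zone and visits $I'$ once every $p$ steps. The return block at a middle visit has hyperbolic flanks longer than $\sqrt Q$, as required.

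Now consider the $N$ orbits from the definition of $Z$. They expand by at most $n^5$, so they all lie in $X$ after the first flank. Two of them then enter the same arc, and the second flank brings them closer than $n^{-12}$. This contradiction proves the claim.

By \eqref{e.nosym}, analyticity and compactness, there is an integer $\alpha$ with the following property. For $\theta$ near $\Gamma$ and $\|x-x'\|\geq\eta$, the function
\[
\Psi(t)=F_\theta(x'+t)-F_\theta(x')-F_\theta(x+t)+F_\theta(x)
\]
satisfies $\max_{|t|\leq t_0}|\Psi(t)|\geq ct_0^\alpha$ for all small $t_0$. Choose a small rational $\delta$ such that $\kappa=e^{-2H\delta q}$ satisfies $\kappa^{\alpha+1}\geq\varrho$. By (T1) and the claim, one fixed $z'$ satisfies $|z-z'|\leq\varrho$ on a proportion at least $c$ of the ball $\{\deg\xi\leq\delta q,\ \|\xi\|_0\leq\kappa\}$.

We use the inequality of Brudnyi and Ganzburg \cite{BrG}: if $V'$ is a measurable subset of a convex body $V\subseteq\R^d$, then every polynomial $P$ of degree $\alpha$ satisfies $\sup_V|P|\leq(4d\,|V|/|V'|)^\alpha\sup_{V'}|P|$. It shows that the Taylor polynomial of $z-z'$ of degree $\alpha$ is at most $B\kappa^{\alpha+1}$ on the whole ball. Its homogeneous parts therefore have norm at most $B\kappa$, and
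\begin{equation}\label{e.tie}
|z(\xi)-z'(\xi)|\leq B\big(\kappa+\|\xi\|_0^{\alpha+1}\big)\qquad(\deg\xi\leq\delta q,\ \|\xi\|_0\leq1/B).
\end{equation}

We contradict this with a kick that is compensated one step later, a device also used in \cite{WZ}. Let $\theta=z(0)+t^-\omega$. Let $x=a_i(t^-)$ and $x'=a_{i'}(t^-)$, both taken over the phase $z(0)$ with $\xi=0$. These points lie in different arcs of $X$. Let $P_0,P_1$ be the polynomials of Lemma~\ref{l.interp} for the points $\theta_{-1}$ and $\theta$ of $\Sigma=\{\theta_k:|k|\leq\delta q/3\}$. For a small constant $\delta'>0$, choose $|t|\leq t_0=e^{-\delta'q}$ with $|\Psi(t)|\geq ct_0^\alpha$, and set
\[
\xi=tP_0-\big(F_\theta(x+t)-F_\theta(x)\big)P_1 .
\]
Up to errors $Be^{-\lambda\delta q/3}$ from distant times, this leaves $a_i(t^-+1)$ unchanged and moves $a_{i'}(t^-+1)$ by $\Psi(t)$. Up to such errors, $z$ thus stays fixed while $z'$ moves by at least $|\Psi(t)|/B$. Applying \eqref{e.tie} at $0$ and at $\xi$ gives
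\[
t_0^\alpha\leq B\big(e^{-\lambda\delta q/3}+\kappa+t_0^{\alpha+1}\big),
\]
which is false if $\delta'$ is small enough.
\end{proof}

So $X$ and $Y$ are single arcs. Fix lifts $\tilde X<\tilde Y<\tilde X+1$ with midpoints $x_*,y_*$. Let $\hat X\supseteq\tilde X$ and $\hat Y\supseteq\tilde Y$ be the corresponding components of $\R\setminus(\tilde Y+\Z)$ and $\R\setminus(\tilde X+\Z)$. A trapping block sends $\hat X$ into $\tilde X+l$ for an integer $l$, its \emph{index}. The index is additive under concatenation and locally constant. A crossing orbit that starts in $\hat X$ ends in $\hat Y+l$ for an integer $l$, its \emph{level}. Deleting a trapping block at either end lowers the level by the index of that block.

Let $K$ be compact. A continuous map $z:K\to\R^k$ is \emph{stably onto} a cube $\Pi$ if, for every continuous $e:K\to\R^k$, the image of $z+e$ contains all points of $\Pi$ farther than $\sup|e|$ from $\partial\Pi$. Here we use the maximum norm. By Tietze's theorem, this property passes to a subcube and its preimage. It also passes to $z+e$, with the cube shrunk by $\sup|e|$.

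The next definition collects what Step 4 will use. In it, and in Step 4, $B$ stands for $e^{o(T)}$.

\begin{definition}\label{d.family}
A \emph{critical family} of scale $T\to\infty$ consists of
\begin{itemize}
\item a $q$-interval $J$ with $T\leq q\leq B$, and the frame $(X,Y)$;
\item a fixed number of signs $\sigma_1,\ldots,\sigma_k$ with sum zero;
\item a cube $\Pi\subseteq J^k$ of side at least $1/B$, on which the coordinates stay $1/B$ away from each other and from the special points;
\item a compact set $K\subseteq\cU$ and a continuous map $z:K\to\Pi$ that is stably onto $\Pi$.
\end{itemize}
\emph{Zone $j$} is the neighbourhood of $z_j$ of radius $\zeta=e^{-\gamma T}$. For some constants $0<\gamma\leq\lambda$ and all forcings in $K$, we require:
\begin{itemize}
\item[(F1)] return blocks outside the zones are $\lambda$-hyperbolic;
\item[(F2)] their index changes by $\sigma_j$ from the left to the right of zone $j$;
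\item[(F3)] for either sign $\sigma$, every orbit crossing a concatenation of return blocks satisfies
\[
\sigma S\geq W/B-CW_{-\sigma},
\]
where $W_{-\sigma}$ is the total weight of the return blocks that begin in zones of sign $-\sigma$.
\end{itemize}
\end{definition}

These conditions remain valid if $\gamma$ is decreased.

\begin{prop}\label{p.3}
There is a critical family with $T=q$.
\end{prop}
\begin{proof}
Let $z_1,\ldots,z_k$ be the critical phases. Let $\Delta_j$ be their defining functions, $t_j^-$ the starting times of their transitions, and $\sigma_j$ the sign of $\partial_s\Delta_j$ at the zero.

\emph{The parameters.} Fix a small $\delta>0$. The points $z_j+(t_j^-+t)\omega$ with $|t|\leq\delta q$ lie in the first return tower over $J$, at distance at least $c/q$ from the ends of their floors. Two of them in the same floor come from distinct zeros of one transition, and these are $1/B$ apart because $N=1$. Lemma~\ref{l.interp} gives polynomials $P_j$ of degree at most $3k\delta q$ that equal $1$ at $z_j+t_j^-\omega$ and vanish at all the other points.

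By \eqref{e.der}, the matrix $(\partial_{P_j}z_i)$ is diagonal up to an error $Be^{-\lambda\delta q}$, with diagonal entries of modulus at least $1/B$. Second derivatives are at most $B$. By the inverse function theorem, $z$ has a continuous right inverse $y\mapsto\xi(y)$ on the cube of radius $e^{-4kH\delta q}$ about $z(0)$, with $\|\xi(y)\|_h\leq Be^{-kH\delta q}$. Let $\delta\to0$ sufficiently slowly, and pass to a subcube $\Pi$ on which the coordinates are separated. Put $K=\tau+\xi(\Pi)$. By Brouwer's theorem, $z$ is stably onto $\Pi$.

\emph{Indices.} We already know (F1), with $\lambda/2$ in place of $\lambda$. Property (F2) holds because exactly one function $\Delta_j$ changes sign across zone $j$.

To compute $\sum\sigma_j$, assume by symmetry that $J=[0,\beta)$, $q^-\omega\equiv\beta$ and $q\omega\equiv-\beta'$, with $0<\beta'<\beta$. Let $G_s$ be the return map and $\nu(s)$ its index. Let $V$ be the $q^-$-step map over the phase $0$. The one-sided limits at the special points are trapping, and satisfy $G_{\beta'-}=V\circ G_{\beta'+}$ and $G_{0+}=G_{\beta-}\circ V$. By the first identity, $V$ sends a point of $\tilde X$ into $\tilde X+l$, where $l=\nu(\beta'-)-\nu(\beta'+)$. The second then gives $\nu(0+)=\nu(\beta-)+l$. Hence
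\[
\sum_j\sigma_j=\nu(\beta'-)-\nu(0+)+\nu(\beta-)-\nu(\beta'+)=0 .
\]

\emph{Property (F3).} Fix a crossing orbit, and call an enlarged transition \emph{active} if the orbit crosses it. An active transition belongs to a return block in some zone $j$. The sums over it satisfy $S/w_{t^+}=\partial_s\Delta^{x,x'}$ and $W/w_{t^+}\leq B$. By \eqref{e.approx}, they satisfy $\sigma_jS\geq W/B$. It remains to show that all other times carry an exponentially small fraction of the total weight. For this it suffices to find, for each such time $t$, a time $t'$ with $|t-t'|\leq q$ and $w_t\leq e^{-cq}w_{t'}$.

Suppose that $t$ lies in an inactive enlarged transition. Then the orbit enters it in $Y$ or leaves it in $X$. Going backwards or forwards through the adjacent quiet blocks multiplies the weight by at least $e^{\lambda\gamma_0q-Cm_0}$, which is enough as $\gamma$ is small.

If $t$ lies in no enlarged transition, consider a nearest cutting time. There the orbit is outside $Y$ or outside $X$. Going $m_0/2$ steps forwards or backwards gains a factor $e^{\lambda m_0/2}/B$. Near the two ends of the orbit the inward direction works, because the orbit is crossing.
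\end{proof}

\subsection*{Step 4: cancellation}

The following statement completes the proof of Theorem~\ref{t.main}.

\begin{prop}\label{p.4}
Every critical family contains a forcing $v$ for which $F+v$ is hyperbolic.
\end{prop}

Along a subsequence, and after decreasing $\gamma$, we are in one of two cases.
\begin{itemize}
\item[(D)] Every sequence of integers $0<t\leq e^{o(T)}$ satisfies $\|t\omega\|\geq e^{-o(T)}$. We then put $\ell=4q$.
\item[(L)] There are denominators $q\leq p\leq B$ with $\beta:=\|p\omega\|\leq\zeta$. We then put $\ell=p\lceil20\sqrt\zeta/\beta\rceil$.
\end{itemize}

We will choose a point $\bar z$ in the middle half of $\Pi$ and keep only the forcings with $|z-\bar z|\leq\sqrt\zeta$. Let $I_j$ and $\hat I_j$ be the intervals about $\bar z_j$ of radii $2\sqrt\zeta$ and $4\sqrt\zeta$. A \emph{window for $j$} is a time interval $[-m^-,m^+]$, with $m^\pm\geq5\ell$, during which the orbit of $\hat I_j$ behaves as follows.
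\begin{itemize}
\item[(W1)] It meets no zone other than zone $j$. It meets zone $j$ only at time $0$ in case (D), and only at multiples of $p$ in $[-\ell/2,\ell/2]$ in case (L).
\item[(W2)] In case (D), each iterate lies in $J$ or is disjoint from it, and the times of the first kind are called \emph{admissible}. In case (L), the iterates at multiples of $p$ lie in $J$, and these times are called admissible. The ends of the window are admissible.
\end{itemize}
We write $G_\theta$ for the block over the window when the phase at time $0$ is $\theta\in\hat I_j$.

\begin{lem}\label{l.passage}
For every window for $j$ the following hold.
\begin{itemize}
\item[(a)] Suppose there is a crossing orbit of level $l$ over a phase within $\sqrt\zeta$ of $I_j$. Then for all $x\in\hat X$ and $y\in\hat Y+l$, the function $\sigma_j(G_\theta(x)-y)$ has exactly one zero $\theta(x,y)$ in $\hat I_j$, and passes there from negative to positive values. Moreover,
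\[
|\partial_x\theta(x,y)|\leq e^{-\lambda m^-/2},\qquad|\partial_y\theta(x,y)|\leq e^{-\lambda m^+/2}.
\]
\item[(b)] There is a phase $\tilde z_j$, continuous in the forcing, with $|\tilde z_j-z_j|\leq B\zeta$ and $G_{\tilde z_j}(x_*)\in y_*+\Z$.
\item[(c)] Consider a smaller window that contains $[-m',m']$ and stays $\ell$ away from the ends of the given one. Every phase in $I_j$ over which it has a crossing orbit lies within $2e^{-\lambda m'/2}$ of a phase $\tilde z_j+t\omega$ with a crossing orbit of the same level. Here $t=0$ in case (D), while $p\mid t$ and $|t|\leq\ell$ in case (L).
\end{itemize}
\end{lem}
\begin{proof}
(a) By (F3), $\sigma_jS\geq W/B$ at every zero. So every zero is simple with the stated sign, and there is at most one. The hyperbolic ends of the window give $W\geq e^{\lambda(m^--\ell)}w_{-m^-}$ and $W\geq e^{\lambda(m^+-\ell)}w_{m^+}$. The two partial derivatives have moduli $w_{-m^-}/|S|$ and $w_{m^+}/|S|$, which gives the bounds. As these are at most $\zeta^2$, the zero continues to all $(x,y)$ without leaving $\hat I_j$.

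(b), (c) in case (D). By (F2), the index of a window changes by $\sigma_j$ across the zone. So $G_\theta(x_*)$ passes through a point of $y_*+\Z$ inside the zone, and this defines $\tilde z_j$. By (a), no other level can occur. The same is true of the smaller window, and the orbit over $\tilde z_j$ crosses it. Now (c) follows from (a).

(b), (c) in case (L). The block $G_\theta$ is a product of $p$-step blocks whose phases are spaced by $\beta$. Outside zone $j$ these are trapping, and their indices on the two sides differ by $\sigma_j$. At most $3\zeta/\beta$ consecutive factors lie in the zone, and each moves points by at most $Cp$. Hence
\begin{equation}\label{e.level}
G_\theta(x)=l_0+\sigma_j(\theta-z_j)/\beta+O(B\zeta/\beta)\qquad(x\in\hat X),
\end{equation}
with an integer $l_0$ that is locally constant in the forcing. We take $\tilde z_j=\theta(x_*,y_*+l_0)$.

Restrict the orbit over $\tilde z_j$ to the smaller window shifted by a multiple $t$ of $p$. This gives a crossing orbit over $\tilde z_j+t\omega$. Increasing $t$ by $p$ removes a factor on one side of the zone and adds one on the other. So the levels run through consecutive integers. By \eqref{e.level} for the smaller window, a level that occurs at $\theta\in I_j$ is therefore attained at some $\tilde z_j+t\omega$ within $B\zeta$ of $\theta$, with $|t|\leq\ell/2$. Again (a) gives (c).

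In both cases $\tilde z_j$ is continuous because the zero in (a) is unique and simple.
\end{proof}

We write $a\ll b$ if $a/b\to0$.

\begin{lem}\label{l.cancel}
Match the indices in pairs $(j,j')$ of opposite signs. Suppose that $\ell\ll n\ll m_1$, and that for each pair $\bar z_{j'}=\bar z_j+n_j\omega$ with an admissible time $n_j\in[n,2n]$. Suppose also that the orbit of $\hat I_j$ obeys the rules (W1) and (W2) throughout $[-m_1,m_1]$, except that it also meets zone $j'$ at the corresponding times around $n_j$. Then some forcing in $K$ gives a hyperbolic map.
\end{lem}
\begin{proof}
Take $m$ with $n\ll m\ll m_1$. For each pair, choose admissible times $t_0,t_3$ within $\ell$ of $-m$ and $m$, as well as $t_1\in[\ell,2\ell]$ and $t_2\in[n_j-2\ell,n_j-\ell]$. Define $\tilde z_j$ by the window $[t_0,t_2]$, and $\tilde z_{j'}$ by the window $[t_1-n_j,t_3-n_j]$. Since $z$ is stably onto and $|\tilde z-z|\leq B\zeta\ll\sqrt\zeta$, some forcing satisfies $\tilde z=\bar z$. We fix this forcing.

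Over the phase $\bar z_j$ we now have two orbits. The orbit $a$ goes from $x_*$ at time $t_0$ to $y_*+\Z$ at time $t_2$. The orbit $r$ goes from $x_*$ at time $t_1$ to $y_*+\Z$ at time $t_3$. Shift the fibre coordinates by integers so that the hyperbolic block $[t_1,t_2]$ has index $0$, $a(t_2)=y_*$ and $r(t_1)=x_*$. Then $a(t_1)\in\tilde Y$ and $r(t_2)\in\tilde X$.

We claim that, for all $\theta\in I_j$, the block between admissible times near $-2m$ and $2m$ is trapping. Suppose that an orbit $x$ crosses it. At an admissible time near $n_j/2$, this orbit is outside $X$ or outside $Y$. By Lemma~\ref{l.blocks}(b) it crosses a window for $j$ or for $j'$ with both margins close to $n/3$. By Lemma~\ref{l.passage}(c), after shifting time by at most $\ell$ we have $|\theta-\bar z_j|\leq e^{-\lambda n/8}$. The orbit still crosses $[t_0,t_3]$.

Lift $x$ so that $x(t_0)\in\hat X$. Let $\iota$ be the integer for which $x(t_3)$ and $r(t_3)+\iota$ lie in the same translate of $\hat Y$. By Lemma~\ref{l.blocks}(c) and \eqref{e.der},
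\begin{equation}\label{e.close}
|x(t_1)-a(t_1)|+|x(t_2)-r(t_2)-\iota|\leq e^{C\ell}\big(|\theta-\bar z_j|+e^{-\lambda m/2}\big)=o(1).
\end{equation}
In particular $x_*<x(t_1)<x_*+1$, and it follows that $\iota\in\{0,1\}$.

Let $\theta^+$ be the phase for which the orbit starting from $x(t_0)$ reaches $y_*$ at time $t_2$. Let $\theta^-$ be the phase for which the orbit starting from $x_*+\iota$ at time $t_1$ reaches $x(t_3)$. By Lemma~\ref{l.passage}(a), both lie within $e^{-\lambda m/3}$ of $\bar z_j$. If $\iota=1$, then $x(t_2)>y_*$ and $x(t_1)<x_*+\iota$. The same lemma gives
\[
\sigma_j(\theta-\theta^+)>0\qquad\text{and}\qquad\sigma_{j'}(\theta-\theta^-)>0 .
\]
If $\iota=0$, both inequalities are reversed. Since $\sigma_{j'}=-\sigma_j$, in either case $\theta$ lies between $\theta^+$ and $\theta^-$. Thus $|\theta-\bar z_j|\leq e^{-\lambda m/3}$, and so $|x(t_2)-y_*|\leq e^{Cn-\lambda m/3}=o(1)$. This contradicts \eqref{e.close}, and the claim follows.

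Along any base orbit, every visit to a zone lies in one of these trapping blocks. We choose one block for each group of visits. Different groups are at least $m_1/2$ apart, and the return blocks between them are hyperbolic. As $m\ll m_1$, parts (a) and (d) of Lemma~\ref{l.blocks} finish the proof.
\end{proof}

In case (L), the cube $\Pi$ may be too small to bring the partners close to each other. We gain the required freedom by inducing once more.

\begin{lem}\label{l.induce}
In case (L), let $Q$ be the denominator following $p$. There are a $Q$-interval $J'$ and a scale $T'$ with the following property. Every cube $\Pi'\subseteq(J')^k$ that is allowed by Definition~\ref{d.family} at scale $T'$ belongs to a critical family of that scale, with the same signs and with forcings in $K$.
\end{lem}
\begin{proof}
Choose $\bar z$ and a $Q$-interval $J'\subseteq J$ such that $\bar z_1,\ldots,\bar z_k$ and $J'$ are $d$-separated modulo $1/p$, where $d\geq1/B$. We take $d$ smaller than the distance of the $\bar z_j$ from $\partial J$. Let $T'$ be the multiple of $p$ closest to $pd/(10\beta)$. Then $\ell\ll T'$ and $Q/B\leq T'\leq Q$. Since $Q\geq1/(2\zeta)$, we also have $Q=e^{o(T')}$. The interval $[-T',T']$ is a window for each $j$, and we use it to define $\tilde z_j$.

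Choose $0\leq n_j<Q$ such that $J'+n_j\omega$ lies within $5\beta$ of $\bar z_j$. During one return to $J'$, the phase makes one turn modulo $1/p$, up to $O(\beta)$. The windows centred at the times $n_j$ are therefore disjoint, lie inside the return, and contain all its visits to zones. Put $z_j'=\tilde z_j-n_j\omega$. The map $\tilde z$ is stably onto the cube of radius $\sqrt\zeta/2$ about $\bar z$. So $z'$, restricted to the preimage of $\Pi'$, is stably onto $\Pi'$.

Let $\gamma'$ be a small constant and $\zeta'=e^{-\gamma'T'}$. Let $m'$ be the multiple of $p$ closest to $4\gamma'T'/\lambda$. Suppose that the block $[n_j-m',n_j+m']$ has a crossing orbit over $\theta\in J'$. By Lemma~\ref{l.passage}(c), $\theta$ is within $\zeta'/2$ of $z_j'+\beta\Z$. The interval $J'$ has length $\beta$, and $z_j'$ is much farther than $\zeta'$ from its ends. So $\theta$ is within $\zeta'/2$ of $z_j'$ itself, and only one level occurs. Lemma~\ref{l.blocks}(a) now gives (F1) with $\lambda/2$, and Lemma~\ref{l.passage}(a) gives (F2).

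For (F3), take an orbit crossing a concatenation of new return blocks, and apply the old (F3). Consider a block $[n_j-m',n_j+m']$ with $\sigma_j=-\sigma$, inside a return that begins outside the new zone $j$. It is trapping, so the orbit enters it in $Y$ or leaves it in $X$. Going backwards or forwards through the rest of the window, we see that its weight is at most $2m'e^{Cm'-\lambda(T'-m')}\leq e^{-\lambda T'/2}$ times the weight of the window. These blocks together contribute at most $e^{-\lambda T'/2}W$ to the old $W_{-\sigma}$, which is absorbed by the term $W/B$. The remainder of the old $W_{-\sigma}$ is part of the new one.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{p.4}]
Match the indices in pairs $(j,j')$ of opposite signs. We verify the hypotheses of Lemma~\ref{l.cancel}.

In case (D), let $d$ be the side of $\Pi$, and let $Q$ be the first denominator above $100/d$. Then $Q\leq B$ by (D). Put $n=qQ$ and $m_1=n^2$. We can choose $n_j\in[n,2n]$ and a point $\bar z$ within $d/10$ of the centre of $\Pi$ with $\bar z_{j'}=\bar z_j+n_j\omega$. Now translate the pairs one after the other, each by at most $d/10$. Since $m_1\leq B$, we can arrange that the orbit of each pair for $2m_1$ steps in both directions stays $1/B$ away from $\partial J$ and from the other pairs. By (D), the orbit of $\bar z_j$ also stays $1/B$ away from $\bar z_j$ and $\bar z_{j'}$, except at the times $0$ and $n_j$. So Lemma~\ref{l.cancel} applies.

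In case (L), apply Lemma~\ref{l.induce}. If (D) holds at the scale $T'$, we conclude as above. Otherwise (L) holds at that scale, with a denominator $p'\geq Q$ and $\beta'=\|p'\omega\|$. These do not depend on $\Pi'$, which we are still free to choose. We have $|J'|\geq1/(2p')$. So we can pick one point $\bar z_j\in J'$ for each pair, such that these points are $c/p'$ apart modulo $1/p'$ and at least $c/p'$ from the special points.

Let $n$ be the multiple of $p'$ closest to $1/(\beta'T'^2)$. Put $m_1=nT'$ and $\bar z_{j'}=\bar z_j+n\omega$. Then $\|n\omega\|$ is comparable to $1/(p'T'^2)=e^{-o(T')}$, so the cube $\Pi'$ of radius $\|n\omega\|/10$ about $\bar z$ is allowed. The new value of $\ell$ satisfies $\ell\ll n$. During $m_1$ steps, the phase drifts modulo $1/p'$ by only $O(1/(p'T'))\ll1/p'$. Hence Lemma~\ref{l.cancel} applies to the induced family.
\end{proof}

\section{Proof of Corollary~\ref{c.main} and Theorem~\ref{t.families}}

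\begin{proof}[\bf Proof of Corollary~\ref{c.main}]
Hyperbolicity and mode-locking are open in all the spaces considered. Analytic maps with $\partial_xF\not\equiv1$ are dense in each of them. The norm $\|u\|_h$ controls both the supremum of $u$ on the strip and all its $C^r$-norms. So density follows from Theorem~\ref{t.main} and Lemma~\ref{l.hyp}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t.families}]
As in \cite{WZJ}, fix a countable dense set of parameters. For each of them, the families in (a), or the forcings in (b), that give a hyperbolic map at this parameter form an open set. In (b) this set is dense by Theorem~\ref{t.main}. In (a) we first add a small multiple of $\sin2\pi x$, if necessary, so that Theorem~\ref{t.main} applies. We then add the resulting forcing to the whole family, which preserves the twist condition. The intersection of these countably many open and dense sets is the required residual set. In (a), the continuous monotone function $\tau\mapsto\rho(F_\tau)$ is then locally constant on an open and dense set, and it increases by one over each period.
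\end{proof}

\begin{thebibliography}{KWYZ}\small
\bibitem[A]{A} A.~Avila, Density of positive Lyapunov exponents for $\mathrm{SL}(2,\R)$-cocycles, \emph{J. Amer. Math. Soc.} 24 (2011), 999--1014.
\bibitem[ABD]{ABD} A.~Avila, J.~Bochi and D.~Damanik, Cantor spectrum for Schr\"odinger operators with potentials arising from generalized skew-shifts, \emph{Duke Math. J.} 146 (2009).
\bibitem[BJ]{BJ} K.~Bjerkl\"ov and T.~J\"ager, Rotation numbers for quasiperiodically forced circle maps -- mode-locking vs.\ strict monotonicity, \emph{J. Amer. Math. Soc.} 22 (2009), 353--362.
\bibitem[Bo]{Bo} V.~Bogachev, \emph{Gaussian Measures}, Amer. Math. Soc., 1998.
\bibitem[BrG]{BrG} Yu.~Brudnyi and M.~Ganzburg, On an extremal problem for polynomials in $n$ variables, \emph{Math. USSR Izv.} 7 (1973).
\bibitem[BG]{BG} X.~Buff and N.~Goncharuk, Complex rotation numbers, \emph{J. Mod. Dyn.} 9 (2015); arXiv:1308.3510.
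\bibitem[GJY]{GJY} L.~Ge, S.~Jitomirskaya and J.~You, The robust Ten Martini Problem, arXiv:2609.15812.
\bibitem[GS]{GS} M.~Goldstein and W.~Schlag, On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations, \emph{Ann. of Math.} 173 (2011).
\bibitem[GSV]{GSV} M.~Goldstein, W.~Schlag and M.~Voda, On the spectrum of multi-frequency quasiperiodic Schr\"odinger operators with large coupling, \emph{Invent. Math.} 217 (2019).
\bibitem[HSY]{HSY} R.~Han, W.~Schlag and F.~Yang, Cantor spectrum at a fixed Diophantine frequency, arXiv:2611.31904.
\bibitem[H]{H} M.~Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, \emph{Comment. Math. Helv.} 58 (1983).
\bibitem[KWYZ]{KWYZ} R.~Krikorian, J.~Wang, J.~You and Q.~Zhou, Linearization of quasiperiodically forced circle flows beyond Brjuno condition, \emph{Comm. Math. Phys.} 358 (2018).
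\bibitem[LYZ]{LYZ} X.~Li, J.~You and Q.~Zhou, Cantor spectrum for typical analytic one-frequency Schr\"odinger operators, arXiv:2612.44493.
\bibitem[SS]{SS} R.~Sturman and J.~Stark, Semi-uniform ergodic theorems and applications to forced systems, \emph{Nonlinearity} 13 (2000).
\bibitem[WZ]{WZ} Jian Wang and Z.~Zhang, Density of mode-locking property for quasi-periodically forced Arnold circle maps, arXiv:2209.02087.
\bibitem[WJ]{WJ} Jing Wang and T.~J\"ager, Abundance of mode-locking for quasiperiodically forced circle maps, arXiv:1504.03887.
\bibitem[WZJ]{WZJ} Jing Wang, Q.~Zhou and T.~J\"ager, Genericity of mode-locking for quasiperiodically forced circle maps, arXiv:1607.01700.
\bibitem[WX]{WX} Y.~Wang and J.~Xu, Genericity and prevalence of Cantor spectrum for all irrational frequencies and nonzero couplings, arXiv:2612.47988.
\bibitem[Y]{Y} L.-S.~Young, Lyapunov exponents for some quasi-periodic cocycles, \emph{Ergodic Theory Dynam. Systems} 17 (1997).
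\bibitem[Z]{Z} Z.~Zhang, On topological genericity of the mode-locking phenomenon, \emph{Math. Ann.} 376 (2020); arXiv:1712.02481.
\end{thebibliography}

\end{document}
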